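\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{teo}{Theorem}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{remark}[teo]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cC{\mathcal{C}}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}

\title{The Nash--Kuiper theorem and the Monge--Amp\`ere system up to $H^2$ in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for every $n\geq 2$ and every $s<2$, each strictly short immersion of a compact Riemannian $n$-manifold into $\R^{n+1}$ is a uniform limit of isometric immersions of class $C^1\cap H^s$. The statement is false for $s=2$, so the critical Sobolev exponent does not depend on the dimension. The approximation theorem also holds for embeddings, in higher codimension, and for the Monge--Amp\`ere system, which extends the Hessian one equation to $n$ variables.
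\end{abstract}

\section{Introduction}

The Hessian one equation
\begin{equation}\label{monge}
v_{xx}v_{yy}-v_{xy}^2=1
\end{equation}
has very few classical solutions on large domains. The entire ones are quadratic polynomials \cite{Jor}. G\'alvez, Mart\'{\i}nez and Mira \cite{GMM} proved that those with $N>1$ isolated singularities in the plane form, modulo equiaffine transformations, a family of dimension $3N-4$. Such results rest on local convexity, which by a theorem of \v{S}ver\'ak \cite{Sve,LMP} is automatic, up to sign, for solutions in the Sobolev space $H^2$. One would like to know at which regularity this rigidity begins, and how the answer depends on the dimension.

Equation \eqref{monge} is a particular case of the \emph{Monge--Amp\`ere system} \cite{Lew}
\begin{equation}\label{M}
Dv^TDv+\sym Dz=A,\qquad v:\Omega\subset\R^n\to\R^k,\quad z:\Omega\to\R^n,
\end{equation}
where $A$ is a given field of symmetric matrices. It corresponds to $n=2$, $k=1$ and $A=-\frac12|x|^2I$. In turn, \eqref{M} is the small slope limit of the equation
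\begin{equation}\label{I}
du\cdot du=g,\qquad u:M^n\to\R^{n+k},
\end{equation}
for the isometric immersions of a Riemannian manifold $(M,g)$. For $k=1$ and $n\geq3$ both systems are overdetermined, and in general they have no smooth solution even locally. Nevertheless, Nash and Kuiper \cite{Nas,Kui} showed that every strictly short immersion is a uniform limit of $C^1$ solutions to \eqref{I}.

The gap between these two behaviours has been studied from both sides. On the flexible side, the Nash--Kuiper theorem has been extended to $C^{1,\alpha}$ for both systems \cite{CDS,LePa,CHI1,CHI2,Ina,InLe}. In codimension one, the exponents $\alpha$ in these works are below $1/3$ and tend to zero as $n$ grows. All $\alpha<1$ are reached in \cite{Kal,CHIL}, in codimensions of order $n^2$. On the rigid side, flat hypersurfaces of class $H^2$ are developable \cite{Pak,LiPa}, and so are flat surfaces of class $W^{1+t,2/t}$ for $t\geq 2/3$ \cite{LPS}.

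In this work we close the gap in the scale $H^s$: \emph{for all $n\geq2$, $k\geq1$ and $s<2$, the Nash--Kuiper theorem holds in $C^1\cap H^s$, both for \eqref{M} and for \eqref{I}. In codimension one, and whenever $k\leq n-2$, it fails for $s=2$.} For example, a ball in the hyperbolic $n$-space embeds isometrically in $\R^{n+1}$ with $2-\varepsilon$ derivatives in $L^2$. For $n\geq3$, no open subset of it does so with two.

Our method is to approximate a subsolution by a piecewise affine exact solution, and then to remove the singularities of the latter. Along a face of codimension $m<n$ this is an $m$-dimensional problem, which we solve by induction. Only isolated singularities remain. Each of them can be replaced by a subsolution on a set of arbitrarily small diameter $w$, where the process starts again. Its weight in the squared $H^{1+t}$ norm is $w^{n-2t}$, and this makes the iteration converge.

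Piecewise affine isometries go back to Zalgaller (see \cite{BuZa}), and we use an extension theorem of Brehm \cite{Bre}. Conti and Maggi \cite{CoMa} rounded the folds of such maps in two dimensions to estimate elastic energies. Induction over a skeleton, with a defect that degenerates in a controlled way, is used in the H\"older theory by Cao and Sz\'ekelyhidi \cite{CaSz}. The linear change of variables relating \eqref{M} and \eqref{I} is the one used by Minty \cite{Min} for monotone maps.

The paper has the following structure. In Section 2 we recall the basic corrugation and construct piecewise affine solutions with uniform local geometry. In Section 3 we remove their singularities, which solves \eqref{M} for $A=0$. Section 4 contains the main result, Theorem \ref{main}, for arbitrary $A$ and $g$. In Section 5 we return to the Hessian one equation and show that the exponent is optimal.

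\section{Construction of the polyhedral solutions}

We treat \eqref{M} and \eqref{I} together, and call them problems (M) and (I). In (M), $\Omega$ is open in $\R^n$, $g$ is the Euclidean metric, and the unknown is a pair $U=(v,z)$. Its \emph{defect} is
\[
R(U)=A-E(U),\qquad E(U)=Dv^TDv+\sym Dz .
\]
The \emph{flat problem} is (M) with $A=0$. In (I), $\Omega$ is an open set in the interior of a compact Riemannian manifold, and $R(U)=g-dU\cdot dU$. To speak of oscillations of tensors, we fix an isometric embedding of the tangent bundle in a trivial bundle.

Constants may depend on $n$, $k$, the smooth data $A$ or $g$, and the parameters named in each statement. They never depend on $\Omega$ or $U$.

\begin{defi}
A \emph{scale} on $\Omega$ is a $1$-Lipschitz function $\ell:\Omega\to(0,1]$ with $B(x,\ell(x))\subset\Omega$ for all $x$. Let $U\in C^1(\Omega)$, let $a>0$ be continuous, and let $0<\sigma\leq1$. The triple $(U,a,\ell)$ is \emph{$\sigma$-admissible} if on each ball $B(x,\ell(x))$
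\[
\sup|R(U)-a^2g|+\osc a^2\leq\sigma\inf a^2,\qquad \osc DU\leq\sigma\inf a .
\]
\end{defi}

Conditions of this kind pass to smaller balls, so the largest radius for which they hold is a $1$-Lipschitz function of the centre. To produce a scale it is therefore enough to bound that radius from below.

For any scale there is a \emph{standard cover} of $\Omega$ by balls $D_i=B(x_i,\ell(x_i)/10)$, obtained from a maximal disjoint family of balls $B(x_i,\ell(x_i)/100)$. The balls $\frac12D_i$ cover $\Omega$. The indices split into a bounded number $J$ of classes, within each of which the balls $4D_i$ are disjoint.

The next lemma is Nash's stage with variable scale. The corrugation is that of \cite{LePa}.

\begin{lem}\label{nash}
There is an exponent $\nu$, and for $L\geq1$ and $\sigma\in(0,1]$ there are positive constants $C(L)$, $\eta(L,\sigma)$, $c(L,\sigma)$, with the following property. Let $U\in C^1(\Omega)$ satisfy $|DU|\leq L$ and $2b^2g\leq R(U)\leq a^2g$, where $0<b\leq a\leq L$ are continuous. Let $\ell$ be a scale such that, on each ball $B(x,\ell(x))$,
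\begin{equation}\label{hyp}
\sup a\leq2\inf a,\qquad \osc R(U)+\osc b^2+\sup a\cdot\osc DU\leq\eta\inf b^2 .
\end{equation}
In problem {\rm (I)} assume also $a^3+a\ell\leq\eta b^2$. Then there is a $\sigma$-admissible triple $(U',b,\ell')$ with
\[
c\,(b/a)^\nu\ell\leq\ell'\leq\ell,\qquad |U'-U|\leq Ca\ell,\qquad |DU'-DU|\leq Ca .
\]
\end{lem}

\begin{proof}
Take a standard cover and $\varphi_i\in C_c^\infty(D_i)$ with $\sum\varphi_i^2=1$ and $|D^j\varphi_i|\leq C_j\ell^{-j}$. We first normalize $U$ on $D_i$. In (M), put $p=Dv(x_i)$ and replace $(v,z)$ by $(v-px,\,z+2p^Tv-p^Tpx)$, which does not change $E$. In (I), use normal coordinates and a rotation of $\R^{n+k}$ to write $U=(x+z/2,v)$ with $Dv(x_i)=0$ and $|Dz|\leq Ca$. Then $dU\cdot dU=I+E(v,z)+\frac14Dz^TDz$.

In both cases $|Dv|\leq C\eta b^2/a$ on $D_i$. Moreover, $R(U)-b^2g$ is within $C\eta b^2$ of a constant form $\sum_{j=1}^n\beta_j^2\,\xi_j\otimes\xi_j$, with $|\xi_j|=1$ and $|\beta_j|\leq Ca$.

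We add the forms $\varphi_i^2\beta_j^2\,\xi_j\otimes\xi_j$ in $nJ$ steps, treating the balls of one class simultaneously. On $D_i$ let $\mu_m$ be the value at $x_i$ of $(a^2/\eta b^2)^m/\ell$. Suppose that the sum $Y$ of the corrections made before step $m$ satisfies $|D^jY|\leq C_ja\mu_{m-1}^{j-1}$ for $j\geq0$, and let $f$ be its $v^1$-component. With $\beta=\varphi_i\beta_j$, $\xi=\xi_j$ and $\mu=\mu_m$, the next correction is
\[
\dot v=\frac{\sqrt2\,\beta}{\mu}\sin(\mu\,\xi\cdot x)\,e_1,\qquad
\dot z=-2\dot v^1\nabla f-\frac{\beta^2}{2\mu}\sin(2\mu\,\xi\cdot x)\,\xi .
\]
It satisfies the same bounds with $\mu_m$. It increases $E$ by
\[
\beta^2\xi\otimes\xi+O\big(a|Dv|+a^2\mu_{m-1}/\mu_m\big)=\beta^2\xi\otimes\xi+O(\eta b^2).
\]
In (I), the term $Dz^TDz$ changes by $O(a^3)$. Thus the final map has $|R(U')-b^2g|\leq C\eta b^2$ and $|D^2(U'-U)|\leq Ca\mu_{nJ}$. The lemma follows with $\eta$ small and $\nu=2nJ+1$.
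\end{proof}

For the rest of this Section we consider the flat problem. On the space of points $X=(x,v,z)\in\R^n\times\R^k\times\R^n$ define
\begin{equation}\label{q}
q(X)=|v|^2+x\cdot z=|u|^2-|y|^2,\qquad y=\frac{x-z}{2},\quad u=\Big(\frac{x+z}{2},\,v\Big),
\end{equation}
and let $\langle\cdot,\cdot\rangle$ be the associated bilinear form. Then $E(U)$ is the form induced by $q$ on the graph of $U$. An affine subspace is \emph{null} if $q$ vanishes on its direction. Null subspaces have dimension at most $n$, and the null $n$-planes are the graphs of the affine isometries $u(y)$.

Let $\cG$ be the Lie group of affine maps whose linear parts multiply $q$ by a positive constant. A \emph{frame} of size $h$ and amplitude $a$ is an element of $\cG$ of the form
\begin{equation}\label{frame}
\begin{pmatrix}x\\ v\\ z\end{pmatrix}\mapsto
\begin{pmatrix}x_0\\ v_0\\ z_0\end{pmatrix}
+h\begin{pmatrix}I&0&0\\ p&aI&0\\ W-p^Tp&-2ap^T&a^2I\end{pmatrix}
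\begin{pmatrix}Ox\\ O'v\\ Oz\end{pmatrix},
\end{equation}
with $O,O'$ orthogonal and $W$ skew. Frames form a group, take graphs to graphs, and multiply $E$ by $a^2$. We read a pair \emph{in the frame} $\cF$ by applying $\cF^{-1}$ to its graph.

A set is \emph{short} if $q(X-X')\leq0$ for all its points $X,X'$. Equivalently, it is the graph of a $1$-Lipschitz map $u(y)$. By Jensen's inequality, the graph of a Lipschitz solution over a convex open set is short. It is also \emph{maximal}: if $x_0$ is in the domain and
\[
|v(x)-v_0|^2+(x-x_0)\cdot(z(x)-z_0)\leq0\qquad\text{for all }x,
\]
then letting $x\to x_0$ from all directions gives $(v_0,z_0)=U(x_0)$. Since $q(\cdot-Y)$ is affine along null lines, the graph contains every null segment with endpoints on it.

A \emph{polyhedral solution} is a continuous solution that locally has finitely many affine pieces. Write $x=(x',x'')\in\R^m\times\R^{n-m}$. The \emph{cylinder} over an $m$-dimensional pair $(v,z)$ is the pair $x\mapsto(v(x'),(z(x'),0))$. It is a solution if $(v,z)$ is.

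\begin{lem}\label{cells}
Let $U$ be a polyhedral solution on a convex open set. Its \emph{cells}, that is, the sets with non-empty interior of the form $\{U=\text{an affine map}\}$, are convex and meet face to face.

For each face $F$ of codimension $m\geq1$ there is a frame of size and amplitude one in which $F\subset\{x'=0\}$ and $U$ is, on the cells containing $F$, the cylinder over a $1$-homogeneous solution $\Gamma_F$ on $\R^m$. The frame can be chosen so that the first component of $\Gamma_F$ satisfies
\begin{equation}\label{point}
v^1(x')\geq c\,|x'|\qquad\text{for some }c>0 .
\end{equation}
\end{lem}

\begin{proof}
We identify cells with their graphs. A cell is the intersection of the graph with a null $n$-plane, so it is convex. Let $S$ be a null segment in the graph that has an interior point in a cell $Z$. For $Y\in Z$, the function $q(\cdot-Y)$ is affine and non-positive on $S$, and vanishes at that point. So it vanishes on $S$. Hence $S\cup Z$ spans a null subspace, and $S\subset Z$. It follows that the intersection of two cells is a face of both.

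Choose a frame in which $F\subset\{x'=0\}$ and $U=0$ on one cell containing $F$. On the cells containing $F$, the pair $U$ depends only on $x'$ and is $1$-homogeneous. The mixed components of $E(U)=0$ give $z''=0$, so $U$ is the cylinder over a cone $\Gamma_F$. By the first paragraph, the graph of $\Gamma_F$ contains no line through the origin.

Any two points $X,Y$ of this graph satisfy $q(X)=q(Y)=0$, hence $\langle X,Y\rangle\geq0$. Suppose that the origin lies in the convex hull of $\{(x',v(x')):|x'|=1\}$. Then $\sum\lambda_iX_i=(0,0,\zeta)$ for some $\lambda_i>0$ and non-zero points $X_i$ of the graph. Pairing with all $Y$ gives $\zeta\cdot x'\geq0$ for all $x'$, so $\zeta=0$. Therefore $\langle X_1,Y\rangle=0$ for all $Y$. By maximality $-X_1$ lies on the graph, a contradiction.

Thus there are $e$ and $p$ with $e\cdot v(x')-p\cdot x'>0$ for $|x'|=1$, and necessarily $e\neq0$. A further change of frame gives \eqref{point}.
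\end{proof}

We say that a pair is a \emph{cylinder along $F$} if it is a cylinder in the above frame. Let $X_F+T_F$ be the affine span of the graph over $F$. The condition then says that the graph of the pair is locally invariant under translations by $T_F$, and is contained in $X_F+T_F^\perp$. In particular, a cylinder along $F$ is a cylinder along each face of $F$.

\begin{teo}\label{poly}
There are $\sigma>0$ and $K\geq1$ with the following property. Let $(U,a,\ell)$ be $\sigma$-admissible for the flat problem, and put $h=\sigma\ell$. Then there are a polyhedral solution $U_0$ on $\Omega$ and frames $\cF_i$, centred at points $x_i$, of size $h_i=h(x_i)$, amplitude $a(x_i)$, and with $p=Dv(x_i)$. The balls $B(x_i,h_i)$ cover $\Omega$, the balls $B(x_i,h_i/3)$ are disjoint, and in each frame:
\begin{enumerate}
\item[(i)] $|U|+|Dv|+|U_0|+|DU_0|\leq K$ on $B_{20}$.
\item[(ii)] At most $K$ faces of $U_0$ meet $B_{20}$. They have diameter at most $5$, and Lemma \ref{cells} holds for them with $c=1/K$ and with a frame whose coefficients are bounded by $K$.
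\item[(iii)] For any two of these faces and $x\in B_{20}$,
\[
\dist(x,F\cap F')\leq K\big(\dist(x,F)+\dist(x,F')\big),\qquad\text{where }\dist(x,\emptyset)=1 .
\]
\end{enumerate}
\end{teo}

\begin{proof}
\emph{The frames.} Take a maximal disjoint family of balls $B(x_i,h_i/3)$. For small $\sigma$ the balls $B(x_i,0.7h_i)$ cover $\Omega$. In a frame as in the statement we have $|Dv|\leq\sigma$ and $|\sym D(z+x)|\leq C\sigma$ on $B_{300}$. By Korn's inequality in $L^{n+1}$ and the Sobolev embedding, we can choose $v_0,z_0,W$ so that $|v|+|z+x|\leq C\sigma$ there. So the graph of $U$ is close to the plane $\{u=0\}$.

Comparing the expressions of $U$ in two frames with $|x_i-x_j|\leq200h_i$, we see from \eqref{frame} that $\cF_i^{-1}\cF_j$ is within $C\sigma$ of a map that acts on $y$ by a rigid motion and on $u$ by an orthogonal transformation.

Now fix a small neighbourhood $\mathcal O$ of the identity in $\cG$, and take any $\gamma_i\in\cF_i\mathcal O$. The maps $\gamma_i^{-1}\gamma_j$ have the same property, with a small error. Call $i$ and $j$ \emph{neighbours} if $|x_i-x_j|\leq5(h_i+h_j)$. Colour the indices with a bounded number of ordered colours, so that distinct neighbours have different colours.

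\emph{The pieces.} Brehm's theorem \cite{Bre} states that a $1$-Lipschitz map from a finite subset of $\R^d$ to $\R^d$ extends to a continuous map of $\R^d$ that is piecewise an affine isometry. Taking $d=n+k$ and restricting to $\R^n$, we see that every finite short set lies on the graph of a piecewise affine isometric map $u(y)$. We only need $u$ on a fixed large cube. For given numbers of points and simplices the conditions on $u$ are semialgebraic. So, taking the least possible number of simplices, we may fix a rule for choosing $u$ that is semialgebraic on each of countably many semialgebraic sets \cite[Ch.~6]{vdD}.

Fix a polytope $Q$ with $B_1\subset Q\subset B_2$. We define, colour by colour, finite unions $\Sigma_i$ of null $n$-simplices. Let $S_i$ consist of the points $\gamma_j(0)$ for all neighbours $j$ of $i$ (including $i$), and of the vertices of $\Sigma_j$ for all neighbours of lower colour. Apply the rule to $\gamma_i^{-1}S_i$, and let $\Sigma_i$ be the image under $\gamma_i$ of the graph of $u|_Q$.

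We must check inductively that $S_i$ is short. The points $\gamma_j(0)$ lie close to $\{u=0\}$, and their $y$-components are $0.6$-separated and $0.8$-dense. So they form a short set, and each extension has $|u|\leq1$ on $Q$. Hence, in any nearby frame, $\Sigma_j$ lies in $\{|u|\leq1.1\}$, and its $y$-projection lies between the balls of radii $0.9$ and $2.1$ about the $j$-th centre.

If two nearby indices $j,j'$ are not neighbours, these bounds show that $q(X-X')<0$ for $X\in\Sigma_j\cup\{\gamma_j(0)\}$ and $X'\in\Sigma_{j'}\cup\{\gamma_{j'}(0)\}$. If they are neighbours, the graph chosen for $j$ contains $\gamma_{j'}(0)$. When $j'$ has lower colour it also contains $\Sigma_{j'}$, because a $1$-Lipschitz map is affine on any simplex whose vertices it maps isometrically. Thus $S_i$ is short.

The same argument shows that, in the frame $\cF_i$, the pieces with centres in $B_{50}$ form a short set. Over $\{|y|<40\}$ this set is therefore the graph of a piecewise affine isometric map with $|u|\leq1.1$.

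Suppose that the $x$-projection is injective on each simplex. Two distinct points of this graph with the same $x$ would be joined by a null segment lying in the graph, which is then impossible. Since $|x-y|\leq1.1$, a degree argument shows that the $x$-projection covers $B_{30}$. No other pieces meet $\{|x|<30\}$. So $\bigcup\Sigma_j$ is, over $B_{30}$, the graph of a polyhedral solution $U_0$. Two points in one cell satisfy $|y-y'|=|u-u'|\leq2.2$, so cells have diameter at most $5$. By Lemma \ref{cells}, (i)--(iii) hold in the frame $\cF_i$ with \emph{some} finite constant.

\emph{The choice of the $\gamma_i$.} Choose the $\gamma_i\in\cF_i\mathcal O$ independently at random, according to left Haar measure. The set $\gamma_i^{-1}\Sigma_i$ depends only on finitely many relative positions $\gamma_i^{-1}\gamma_j$. Since $k\geq1$, the group $SO(n+k)$ acts transitively on the directions of null $n$-planes. So, for a fixed null $n$-plane $\Pi$, the $\gamma\in\cG$ for which $x$ is not injective on $\gamma\Pi$ form a proper analytic subset of each component of $\cG$. By Fubini's theorem, the injectivity assumed above holds almost surely.

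Let $\mathcal B_i$ be the event that injectivity or one of (i)--(iii) fails in the frame $\cF_i$, for a given $K$. There is a bound $d$ such that each $\mathcal B_i$ depends on at most $d$ of the variables $\gamma_j$, and each variable affects at most $d$ events. The elements $\cF_i^{-1}\gamma_j$ that determine $\mathcal B_i$ lie in a fixed compact set and have bounded joint density. Thus their law is dominated by a fixed finite measure. Only finitely many patterns of neighbours and colours occur.

For each pattern, consider the configurations that give a polyhedral solution for which (i)--(iii) fail with constant $K$. They form a Borel set, which decreases to the empty set as $K\to\infty$. Hence there is $K=K(n,k)$ such that every $\mathcal B_i$ has probability less than $(2d)^{-d}$.

Finally we use the method of conditional probabilities \cite{ErSe}. Fix the variables one at a time. By Markov's inequality, each can be fixed so that the conditional probability of every event it affects is multiplied by at most $2d$. In the end each $\mathcal B_i$ has conditional probability less than one, so it does not occur.
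\end{proof}

From now on $\sigma$ denotes the constant of Theorem \ref{poly}, chosen to serve in all dimensions up to $n$.

\section{Removing the singularities}

In this Section we solve the flat problem with estimates. We begin with a convergence criterion, valid for both (M) and (I).

Fix $t\in(0,1)$. The \emph{weight} of an admissible triple is $\omega=a^2\ell^{-2t}$. For $f\geq0$ and $\alpha>0$ we write
\[
f\prec\alpha\,\omega\qquad\text{if}\qquad\int_{B(x,\ell(x)/2)}f\leq\alpha\,\omega(x)\,\ell(x)^n\quad\text{for all }x\in\Omega .
\]
The weight is comparable to a constant on each such ball. So $\omega\prec C\omega$, and by Vitali's covering lemma $f\prec\omega$ implies $\int_\Omega f\leq C\int_\Omega\omega$. For the same reason there is a constant $C_*$ with the following property. If $\omega'$ is the weight of an admissible triple on $\Omega'\subset\Omega$ with $\ell'\leq\ell$, and $f,\omega'$ are extended by zero outside $\Omega'$, then
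\begin{equation}\label{trans}
f\prec\alpha\,\omega',\quad\omega'\prec\beta\,\omega\qquad\Longrightarrow\qquad f\prec C_*\alpha\beta\,\omega .
\end{equation}

\begin{defi}
An admissible triple $(U',a',\ell')$ on $\Omega'\subset\Omega$ is a \emph{refinement} of $(U,a,\ell)$ with constant $C$ if $U'$ extends to a $C^1$ map on $\Omega$ with zero defect outside $\Omega'$, the functions $a',\ell'$ extend continuously by zero, and
\begin{gather}
a'\leq a/2,\qquad\ell'\leq\ell/2,\qquad\omega'\prec\omega/(2C_*),\label{r1}\\
|U'-U|\leq Ca\ell,\qquad|DU'-DU|\leq Ca,\label{r2}\\
\osc_{B(x,r)}DU'+\sup_{B(x,r)}a'\leq G(x)\,r^t\qquad\text{for }\ell'(x)\leq r\leq\ell(x),\label{r3}
\end{gather}
for some function $G$ with $G^2\prec C\omega$.
\end{defi}

\begin{lem}\label{limit}
Let $(U_j,a_j,\ell_j)$ be successive refinements of $(U,a,\ell)$ with a fixed constant. Then $U_j$ converges to a $C^1$ solution $V$ on $\Omega$, and
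\begin{equation}\label{est}
\begin{gathered}
|V-U|\leq Ca\ell,\qquad|DV-DU|\leq Ca,\\
\osc_{B(x,r)}DV\leq G(x)\,r^t\quad\text{for }r\leq\ell(x),\qquad G^2\prec C\omega .
\end{gathered}
\end{equation}
In particular, $V\in H^s_{\rm loc}(\Omega)$ for $s<1+t$.
\end{lem}

\begin{proof}
Extend $U_{j+1}$ by $U_j$ outside $\Omega_j$. By \eqref{r2} the result is $C^1$ on $\Omega$, the sequence converges, and $|DV-DU_j|\leq Ca_j$. Since $|R(U_j)|\leq Ca_j^2$, the limit is a solution. Let $G_j$ be the function in \eqref{r3} for the step from $j$ to $j+1$. By \eqref{trans} and \eqref{r1}, $\omega_j\prec C2^{-j}\omega$, and hence $G_j^2\prec C2^{-j}\omega$. For $\ell_{j+1}(x)\leq r\leq\ell_j(x)$ we get $\osc_{B(x,r)}DV\leq CG_j(x)r^t$. So \eqref{est} holds with $G^2=C\sum G_j^2$. The last assertion follows by inserting \eqref{est} in the Gagliardo seminorm of $DV$.
\end{proof}

For two maps $U,V$ we denote by $\langle V-U,dU\rangle$ the tangential part of their difference. In (I) this is the one-form $\xi\mapsto(V-U)\cdot\partial_\xi U$. In (M), with $V-U=(\dot v,\dot z)$, it is $\xi\mapsto\dot v\cdot\partial_\xi v+\frac12\dot z\cdot\xi$.

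\begin{teo}\label{flat}
For $t\in(0,1)$ and $L\geq1$ there are $a_0,C>0$ with the following property. If $(U,a,\ell)$ is $\sigma$-admissible for the flat problem, $|DU|\leq L$ and $a\leq a_0$, then there is a $C^1$ solution $V$ on $\Omega$ satisfying \eqref{est} and
\begin{equation}\label{tang}
|\langle V-U,dU\rangle|\leq Ca^2\ell .
\end{equation}
\end{teo}

Before proving this, we show how to trade an isolated conical singularity for a subsolution on a bounded set. A $C^1$ pair $V$ is called \emph{$t$-regular with constant $K$} if $|DV|\leq K$ and $\osc_{B(x,r)}DV\leq G(x)r^t$ for $r\leq1$, where $G$ has $L^2$ norm at most $K$ on every unit ball. Here balls are intersected with the domain of $V$.

\begin{lem}\label{blunt}
Let $m\geq2$, $0<t<t'<1$ and $K\geq1$. There are $\rho\geq2K$ and $L$, and for any $\sigma',b_0\in(0,1)$ there is $C$, with the following property. Let $\Gamma$ be a $1$-homogeneous solution on $\R^m$ with $|D\Gamma|\leq K$, satisfying \eqref{point} with $c=1/K$. Let $V$ be a solution on $\{K<|x|<2\rho\}$, $t'$-regular with constant $K$, such that $|V-\Gamma|\leq K$.

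Then there are an open set $\cC$ with $\overline{B_K}\subset\cC\subset B_\rho$, and a $C^1$ pair $V'$ on $B_{2\rho}$ with $|V'|+|DV'|\leq L$ and $V'=V$ outside $\cC$. On $\cC$ there is a $\sigma'$-admissible triple $(V',b,\lambda)$ with $b\leq b_0$. The functions $b,\lambda$ extend continuously by zero, and
\begin{equation}\label{core}
\osc_{B(x,r)}DV'+\sup_{B(x,r)}b\leq G(x)\,r^t\quad\text{for }r\geq\lambda(x),\qquad\int G^2\leq C .
\end{equation}
In particular, $\int_\cC b^2\lambda^{-2t}\leq C$.
\end{lem}

\begin{proof}
Fix an integer $N$ with $N(1-t/t')\geq2\nu+6$, where $\nu$ is given by Lemma \ref{nash}. Put $\rho=2K\mu$ with $\mu$ large, and replace $V$ by $\mu^{-1}V(\mu\,\cdot)$. Now $V=(v,z)$ is defined for $K/\mu<|x|<4K$, and $|V-\Gamma|\leq K/\mu$. By \eqref{point}, the function $f=(1-v^1)_+$ takes values in $[0,2]$ and vanishes for $|x|\geq2K$. Set $\varepsilon=2^{-N}$, $\tau=(2K(N+2))^{-2}$ and
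\[
\widetilde V=\Big(v+\frac{\varepsilon f^{N+1}}{N+1}\,e_1,\ \ z-\varepsilon\tau f^{N+2}x\Big).
\]
For a unit vector $\xi$, and with $\kappa=\partial_\xi v^1$, the equation $E(V)=0$ gives
\begin{equation}\label{def}
R(\widetilde V)(\xi,\xi)=\varepsilon f^N\Big((2-\varepsilon f^N)\kappa^2-\tau(N+2)(x\cdot\xi)f\kappa+\tau f^2\Big).
\end{equation}
The middle term in the bracket has absolute value at most $\sqrt\tau f|\kappa|\leq\frac12(\kappa^2+\tau f^2)$. Hence
\begin{equation}\label{pinch}
c\,f^{N+2}I\leq R(\widetilde V)\leq Cf^NI ,
\end{equation}
with constants independent of $\mu$.

Next we fill the hole. Define $\widetilde\Gamma$ from $\Gamma$ by the same formula, and mollify it at scale $1/\mu$. On $B_{1/4K}$ we have $f\geq1/2$ for both $V$ and $\Gamma$. Since $E(\cdot)(\xi,\xi)$ is a convex function of the gradient, the mollified pair has defect at least $cI$ on $B_{1/8K}$. It differs from $\widetilde V$ by $O(1/\mu)$. Interpolate between the two with a fixed cut-off on $B_{1/8K}\setminus B_{1/16K}$. By convexity again, the defect there is at least $(c-C/\mu)I$.

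We now fix $\mu$ large, and interpolate $f$ in the same way. We obtain a $t'$-regular pair $\widetilde V$ on $B_{4K}$, with some function $G_0\geq1$, and a Lipschitz function $f$ for which \eqref{pinch} holds. Let $\cC=\{f>0\}$.

For $r\leq cf(x)$, formula \eqref{def} gives $\osc_{B(x,r)}R(\widetilde V)\leq Cf(x)^{N-1}G_0(x)r^{t'}$. The same bound is clear on $B_{1/4K}$. Take $a=Cf^{N/2}$ and $b=c_1f^{N/2+1}$, with $c_1$ small. Then \eqref{hyp} holds on the balls of radius
\[
\big(c\,f(x)^{N/2+3}/G_0(x)\big)^{1/t'} .
\]
Lemma \ref{nash} gives a $\sigma'$-admissible triple $(V',b,\lambda)$ on $\cC$. It satisfies $|DV'-D\widetilde V|\leq Cf^{N/2}$ with a constant independent of $\sigma'$ and $b_0$, and $V'$ extends by $\widetilde V$ to a $C^1$ pair. The scale $\lambda$ is at least $cf^\nu$ times the above radius. By the choice of $N$,
\[
f^{N/2}\lambda^{-t}\leq CG_0\,f^{N/2-\nu-(N/2+3)t/t'}\leq CG_0 .
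\]
So for $r\geq\lambda(x)$ we have $\sup_{B(x,r)}f^{N/2}\leq f(x)^{N/2}+Cr^t\leq CG_0(x)r^t$. This gives \eqref{core}, and it only remains to undo the rescaling.
\end{proof}

\begin{remark}\label{fill}
Suppose that Theorem \ref{flat} is known in dimension $m$. Take $\sigma'=\sigma$ and $b_0=a_0(t,L)$ in Lemma \ref{blunt}, and apply the theorem on $\cC$. We obtain a $C^1$ \emph{solution} on $B_{2\rho}$ which equals $V$ outside $B_\rho$. It is $t$-regular, with a constant depending only on $K,t,t'$. Indeed, \eqref{core} controls the radii $r\geq\lambda(x)$, and \eqref{est} controls the radii $r\leq\lambda(x)$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{flat}]
We argue by induction, assuming the theorem in the dimensions $2\leq m<n$. Let $(U,a,\ell)$ be $\sigma$-admissible with $|DU|\leq L+1$ and $a\leq1$. We shall construct a $\sigma$-admissible refinement.

Take $U_0$, $h$ and $\cF_i$ from Theorem \ref{poly}. By (i), on $B(x_i,h_i)$ the pair $U$ is within $Cah$ of an affine map with gradient $(p,W-p^Tp)$. As $\osc DU\leq\sigma a$, this gradient is within $Ca$ of $DU$. Therefore, by \eqref{frame}, any pair that is bounded in $C^1(B_1)$ in all the frames $\cF_i$ satisfies \eqref{r2} and \eqref{tang}.

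Fix exponents $1>t_0>\dots>t_n=t$, and let $w>0$ be small. We claim that for $0\leq m\leq n-1$ there are a constant $K_m$, independent of $w$, and a $C^1$ solution $U^m$, defined at the points $x$ whose distance to all faces of codimension greater than $m$ exceeds $K_mwh(x)$, such that:
\begin{enumerate}
\item[(a)] on $B_{10}$, in each frame $\cF_i$, we have $|U^m-U_0|\leq K_mw$, and the rescaled pair $w^{-1}U^m(w\,\cdot)$ is $t_m$-regular with constant $K_m$;
\item[(b)] if every face within distance $K_mwh(x)$ of $x$ contains the face $F$, then $U^m$ is a cylinder along $F$ near $x$.
\end{enumerate}
For $m=0$ we take $U^0=U_0$. Suppose that $U^{m-1}$ is given, with $1\leq m\leq n$, and let $F$ be a face of codimension $m$. Choose a frame $\cF_i$ whose unit ball meets $F$, and compose it with the frame in (ii). In these coordinates, and for constants $\rho'\gg\rho\geq4K_{m-1}$, consider the tube
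\[
\mathcal T_F=\{(x',x''):\ |x'|<2\rho w,\ (0,x'')\in F,\ \dist((0,x''),\partial F)>\rho'w\}.
\]
For a vertex this is just a ball. If $\rho'/\rho$ is large and $w$ is small, (iii) shows that every face within distance $3\rho w$ of $\mathcal T_F$ contains $F$. So the tubes of codimension $m$ are disjoint.

By (b), on $\mathcal T_F\cap\{|x'|>2K_{m-1}w\}$ the solution $U^{m-1}$ is the cylinder over $wV(x'/w)$, for an $m$-dimensional solution $V$. By (a) and (ii), $V$ and $\Gamma_F$ satisfy the hypotheses of Lemma \ref{blunt} with $t'=t_{m-1}$, and with a constant independent of $\rho$ and $w$. For $m\geq2$ we take $\rho$ from that lemma, applied with the exponent $t_m$.

If $m=1$, then $V=\Gamma_F$ and its $v$-component is $\alpha x'+\beta|x'|$. Replace $|x'|$ by a fixed smooth even function $\phi$ with $\phi=|x'|$ for $|x'|\geq1$ and $\int_{-1}^1\phi'^2=2$. This does not change $\int_{-1}^1|dv/dx'|^2$. So integrating $dz/dx'=-|dv/dx'|^2$ gives a smooth solution equal to $\Gamma_F$ for $|x'|\geq1$. If $2\leq m<n$, we replace $V$ by the solution of Remark \ref{fill}.

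In both cases let $U^m$ be the corresponding cylinder in each tube, and $U^{m-1}$ elsewhere. For $K_m\gg\rho'$ the ends of the tubes lie outside the domain of $U^m$. So $U^m$ is a $C^1$ solution satisfying (a). Property (b) persists because a cylinder along $F$ is a cylinder along each face of $F$. This proves the claim.

Finally let $m=n$. At each vertex we replace $V$ by the pair $V'$ of Lemma \ref{blunt}, with $b_0=1/4$ and with $\sigma'$ small in terms of $\sigma$, $K$ and $L$. This defines a $C^1$ pair $U'$ on all of $\Omega$, bounded in $C^1$ in every frame. Let $\Omega'$ be the union of the rescaled sets $\cC$, and on each of them put $a'=a(x_i)\,b$ and $\ell'=wh_i\lambda$. Then $(U',a',\ell')$ is $\sigma$-admissible on $\Omega'$, and $U'$ is a solution elsewhere.

Each vertex contributes to $\int\omega'$ the amount
\[
a(x_i)^2(wh_i)^{n-2t}\int_\cC b^2\lambda^{-2t}\leq Cw^{n-2t}\,\omega(x_i)\,\ell(x_i)^n .
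\]
Only boundedly many vertices contribute in each ball $B(x,\ell(x)/2)$. Hence
\[
\omega'\prec Cw^{n-2t}\omega ,
\]
with $C$ independent of $w$. Since $n>2t$, we can now fix $w$ so that \eqref{r1} holds. Estimate \eqref{r3} follows from (a) and \eqref{core} for $r\leq wh(x)/2$, and from \eqref{r2} for larger $r$. So we have a refinement.

If $a_0$ is small, the bound $|DU|\leq L+1$ persists when this construction is iterated. Lemma \ref{limit} then gives $V$ and \eqref{est}. Finally, \eqref{tang} follows by summing the inequalities
\[
|\langle U_{j+1}-U_j,dU\rangle|\leq Ca_j^2\ell_j+Ca_j\ell_j|DU_j-DU|\leq C2^{-j}a^2\ell .\qedhere
\]
\end{proof}

\section{The approximation theorem}

We can now state the main result.

\begin{teo}\label{main}
Let $n\geq2$, $k\geq1$ and $s<2$.
\begin{enumerate}
\item[(I)] Let $(M,g)$ be a smooth compact Riemannian $n$-manifold, possibly with boundary. Every smooth immersion $u:M\to\R^{n+k}$ with $du\cdot du<g$ is a uniform limit of isometric immersions of class $C^1\cap H^s$. If $u$ is an embedding, they can be chosen to be embeddings.
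\item[(M)] Let $M\subset\R^n$ be the closure of a smooth bounded domain, and let $A$ be smooth on $M$. Every smooth pair $(v,z):M\to\R^k\times\R^n$ with $Dv^TDv+\sym Dz<A$ is a uniform limit of solutions to \eqref{M} of class $C^1\cap H^s$.
\end{enumerate}
\end{teo}

Any immersion of a compact manifold becomes strictly short after a homothety. So we have:

\begin{cor}
If a compact $n$-manifold immerses (resp.\ embeds) smoothly in $\R^{n+k}$, $k\geq1$, then for every smooth metric and every $s<2$ it does so isometrically in the class $C^1\cap H^s$.
\end{cor}

To prove the theorem we glue solutions of local flat problems. A cut-off that decays exponentially reduces the amplitude by a factor $\delta$ at the cost of a power of $\log(1/\delta)$, and this cost is absorbed by a slight decrease of the exponent.

\begin{lem}\label{glue}
For $t\in(0,1)$ and $L\geq1$ there are $\sigma_0,\kappa,C>0$ with the following property. Let $(U,a,\ell)$ be $\sigma_0$-admissible for {\rm (M)} or {\rm (I)}, with $a$ constant, $|DU|\leq L$, $a\leq\kappa$ and $\ell\leq\kappa a$. Then it has a $\sigma_0$-admissible refinement with constant $C$, for which $\Omega'=\Omega$, $a'$ is constant and $\ell'\leq\kappa a'$.
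\end{lem}

\begin{proof}
Fix $t'\in(t,1)$ and a standard cover $\{D_i\}$. Take a partition of unity $\psi_1+\dots+\psi_J=1$, where $\psi_j$ is supported in the balls of the $j$-th class and $|\nabla\psi_j|\leq C/\ell$. The constants are chosen in the following order: first $\sigma_J=\sigma/100\gg\sigma_{J-1}\gg\dots\gg\sigma_0$, then $\delta$, and then $\kappa$. Put
\[
\Lambda=\log(1/\delta),\qquad a'=\delta a/\sigma_0,\qquad a_j=2^{-j}\delta^{\psi_1+\dots+\psi_j}a .
\]
We work with the modified defect $\widetilde R=R-a'^2g$, that is, with the data $A-a'^2I$ or $(1-a'^2)g$. For it we construct $2\sigma_j$-admissible triples $(U_j,a_j,\ell_j)$, $0\leq j\leq J$, with $\ell_j\leq\ell$ and
\begin{equation}\label{ind}
|U_j-U|\leq Ca\ell,\qquad|DU_j-DU|\leq Ca,\qquad a_j^2\ell_j^{-2t'}\prec C\Lambda^{2j}a^2\ell^{-2t'} .
\end{equation}
Here $C$ is independent of $\delta$. For small $\delta$ we can start with $(U,a,\ell)$.

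\emph{Local solutions.} Given the $j$-th triple, put $\lambda=\sigma_j\ell_j/\Lambda$, and let $D_i$ be a ball of class $j+1$. We claim that on $3D_i$ there is a $C^1$ map $V$ with $|\widetilde R(V)|\leq C\ell^2$ that satisfies \eqref{est} and \eqref{tang} for the triple $(U_j,a_j,\lambda)$ and the exponent $t'$. The constants here are independent of $\sigma_0,\dots,\sigma_{J-1}$ and $\delta$.

In (M), the first order Taylor polynomial of $A-a'^2I$ at $x_i$ is the symmetric gradient of a quadratic vector field, which we subtract from $z$. In (I) we use normal coordinates $y$ for $(1-a'^2)g$. In both cases the data become flat up to $O(\ell^2)$, and the oscillation of $DU_j$ changes by $O(\ell)$. These errors are negligible, since $\ell\leq\kappa a$ and $a_j\geq2^{-J}\delta a$. In (M) the claim now follows from Theorem \ref{flat} on $4D_i$, with the scale $\lambda$ reduced near the boundary.

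In (I), rotate $\R^{n+k}$ so that $U_j=(u',u'')$ has differential $(I,0)+O(a)$, and put
\[
x=\tfrac12(y+u'),\qquad v=u'',\qquad z=2(u'-y).
\]
Then $|dv|^2+dx\cdot dz=|dU_j|^2-|dy|^2$ and $D_yx=I+O(a)$. So the graph of $U_j$ is the graph of a pair $(v,z)(x)$ that is $\sigma$-admissible for the flat problem, with amplitude $a_j$ and scale $\lambda/2$. Theorem \ref{flat} gives a solution with gradient $O(a)$. Its graph is therefore the graph over $y$ of an isometric immersion $V$ of the Euclidean metric.

Points of the two graphs with the same $y$ have $x$-coordinates within $Ca_j\lambda$ of each other, so \eqref{est} carries over. Moving this distance along the graph of $V$ produces a displacement that is tangent to the graph of $U_j$, up to an error $O(a_j^2\lambda)$. As $q$ is $O(a_j^2)$ on unit tangent vectors of that graph, \eqref{tang} also carries over. This proves the claim.

\emph{Interpolation.} Let $\chi=\delta^{2\psi_{j+1}}$, so that $\lambda|\nabla\chi|\leq C\sigma_j\chi$. Define $Y=\chi U_j+(1-\chi)V$, which equals $U_j$ outside the balls of class $j+1$. By \eqref{est} and \eqref{tang}, for small $\kappa$,
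\begin{align*}
DY&=DV+\chi\,(DU_j-DV)+O(\sigma_j\chi a_j),\\
\widetilde R(Y)&=\chi a_j^2\,g+\chi(1-\chi)\,S+O(\sigma_j\chi a_j^2).
\end{align*}
Here $S$ is the form $|dU_j-dV|^2$ in (I), and the same expression for the $v$-components in (M). In both cases $0\leq S\leq Ca_j^2g$. With $b=a_{j+1}=\frac12\chi^{1/2}a_j$ we obtain
\[
2b^2g\leq\widetilde R(Y)\leq C_1^2b^2g .
\]

Let $G$ be the function in \eqref{est} on the balls $2D_i$ of this class, and zero elsewhere. On any ball $B(x,r)$ with $r\leq\lambda(x)$ and $G(x)r^{t'}\leq\sigma_jb(x)$, the two formulas give
\[
\osc\widetilde R(Y)+\osc b^2+\sup(C_1b)\cdot\osc DY\leq C_2\sigma_j\inf b^2 .
\]
The constants $C_1,C_2$ do not depend on $\sigma_j$. We choose $\sigma_j$ so small that Lemma \ref{nash} applies, with $C_1b$ in place of $a$ and with accuracy $\sigma_{j+1}$. Its additional hypothesis in (I) holds for small $\kappa$. We get a triple $(U_{j+1},a_{j+1},\ell_{j+1})$ with
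\[
a_{j+1}^2\ell_{j+1}^{-2t'}\leq C\big(a_j^2\lambda^{-2t'}+G^2\big)\prec C\Lambda^2a_j^2\ell_j^{-2t'} .
\]
By \eqref{trans}, this proves \eqref{ind} for $j+1$.

\emph{Conclusion.} Put $U'=U_J$ and $\ell'=\min\{\ell_J,\delta\ell\}$. Since $a_J=2^{-J}\sigma_0a'$, the triple $(U',a',\ell')$ is $\sigma_0$-admissible for the original defect, and $\ell'\leq\kappa a'$. Moreover,
\[
\omega'\leq C(\delta\ell)^{2(t'-t)}\big(a_J^2\ell_J^{-2t'}+a^2\ell^{-2t'}\big)\prec C\Lambda^{2J}\delta^{2(t'-t)}\,\omega .
\]
So \eqref{r1} holds for small $\delta$. Estimate \eqref{r2} is contained in \eqref{ind}. It implies \eqref{r3} with $G=Ca\ell'^{-t}$, whose square is a fixed multiple of $\omega'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $t\in(0,1)$ with $s<1+t$. If $M$ has boundary, extend all the data to a slightly larger compact manifold. Let $\Omega$ be the interior of that manifold, or $M$ itself if there is no boundary.

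For every small constant $a>0$ there is a $C^1$ map $U$, as close as we wish to the given one, with $|R(U)-a^2g|\leq\sigma_0a^2$. Its differential is bounded by a constant $L$ independent of $a$ and $\sigma_0$. In (I) this is the Nash--Kuiper theorem \cite{Nas,Kui} for the metric $(1-a^2)g$, and $U$ can be taken to be an embedding if $u$ is one. In (M) it follows from Lemma \ref{nash} with a small scale, applied on a slightly larger domain.

Use the constants of Lemma \ref{glue} for $L+1$. For every sufficiently small scale $\ell$, the triple $(U,a,\ell)$ is $\sigma_0$-admissible. If $a$ is small, Lemma \ref{glue} can be applied indefinitely. By Lemma \ref{limit} we get a $C^1$ solution $V\in H^s_{\rm loc}(\Omega)$ with $|V-U|\leq Ca\ell$ and $|DV-DU|\leq Ca$.

Suppose finally that $U$ is an embedding and $Ca<1/4$. On balls of some radius $r_0$, independent of $\ell$, the differential $DV$ stays within $1/2$ of a linear isometry in normal coordinates. So $V$ is injective on these balls. Points of $M$ at distance at least $r_0$ have distinct images once $\sup\ell$ is small. Hence $V|_M$ is an embedding.
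\end{proof}

\section{The Hessian one equation and the limit exponent}

For a field $S$ of symmetric matrices let $\mathcal LS=\sum_{i,j}\partial_{ij}S_{ij}-\Delta\operatorname{tr}S$. This operator annihilates symmetric gradients. For a smooth function $v$ we have $\mathcal L(\nabla v\otimes\nabla v)=2\sigma_2(D^2v)$, where $\sigma_2$ now denotes the second elementary symmetric function of the eigenvalues. A function $v\in C^1$ is thus called a \emph{very weak solution} of $\sigma_2(D^2v)=1$ if $\mathcal L(\nabla v\otimes\nabla v)=2$ in the sense of distributions. For $n=2$ this is the Hessian one equation \eqref{monge}.

\begin{cor}\label{hess}
Let $\Omega\subset\R^n$ be a smooth bounded domain, $n\geq2$, and let $s<2$. The very weak solutions of $\sigma_2(D^2v)=1$ in $C^1(\overline\Omega)\cap H^s(\Omega)$ are dense in $C^0(\overline\Omega)$.
\end{cor}

\begin{proof}
The field $A=-\frac{|x|^2}{n(n-1)}I$ has $\mathcal LA=2$. For any smooth $v$, the pair $(v,-cx)$ satisfies the hypothesis of Theorem \ref{main} when $c$ is large.
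\end{proof}

For $n=2$, \v{S}ver\'ak's theorem shows that Corollary \ref{hess} is false when $s=2$. So the local convexity on which the classifications in \cite{Jor,GMM} rest is forced by $H^s$ regularity exactly when $s\geq2$. The same threshold appears in every dimension.

\begin{cor}
Suppose that $k=1$ or $k\leq n-2$. Then each part of Theorem \ref{main} holds for the exponent $s$ if and only if $s<2$.
\end{cor}

\begin{proof}
Let $n=2$ and $k=1$. Part (M) fails for $s=2$, as we have just seen. An $H^2$ isometric immersion of the flat unit disk into $\R^3$ is developable \cite{Pak}. So it maps some radius isometrically onto a segment, and cannot be uniformly close to a map with small image. Hence (I) fails too.

Let now $k\leq n-2$. For smooth $u$, the expression $\partial_{ij}u\cdot\partial_{lm}u-\partial_{im}u\cdot\partial_{lj}u$ is a linear combination of second derivatives of the coefficients of $du\cdot du$. This identity passes to the limit in $H^2$. So an $H^2$ isometric immersion satisfies the Gauss equation almost everywhere.

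By \^Otsuki's lemma \cite{Ots}, if a symmetric bilinear map $\beta:\R^n\times\R^n\to\R^k$ satisfies
\[
\beta(\xi,\xi)\cdot\beta(\zeta,\zeta)-|\beta(\xi,\zeta)|^2<0
\]
for all orthonormal $\xi,\zeta$, then $k\geq n-1$. Therefore no open subset of the hyperbolic $n$-space has an $H^2$ isometric immersion into $\R^{n+k}$.

In the same way, an $H^2$ solution of \eqref{M} with $A=|x|^2I$ would satisfy $\partial_{\xi\xi}v\cdot\partial_{\zeta\zeta}v-|\partial_{\xi\zeta}v|^2=-2$ almost everywhere, for all orthonormal $\xi,\zeta$. This is impossible for the same reason.
\end{proof}

For $k\geq\max\{2,n-1\}$ we do not claim that Theorem \ref{main} is optimal. The construction concentrates the large oscillations of the gradient on small sets, and it does not decide the optimal H\"older exponent.

\begin{thebibliography}{CHIL}

\bibitem[Bre]{Bre} U. Brehm, Extensions of distance reducing mappings to piecewise congruent mappings on $\R^m$, \emph{J. Geom.} 16 (1981), 187--193.

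\bibitem[BuZa]{BuZa} Yu.D. Burago, V.A. Zalgaller, Isometric piecewise linear immersions of two-dimensional manifolds with polyhedral metrics into $\R^3$, \emph{St. Petersburg Math. J.} 7 (1996), 369--385.

\bibitem[CHI1]{CHI1} W. Cao, J. Hirsch, D. Inauen, $C^{1,1/3-}$ very weak solutions to the two dimensional Monge--Amp\`ere equation, arXiv:2310.06693.

\bibitem[CHI2]{CHI2} W. Cao, J. Hirsch, D. Inauen, A Nash--Kuiper theorem for isometric immersions beyond Borisov's exponent, arXiv:2503.13867.

\bibitem[CHIL]{CHIL} W. Cao, J. Hirsch, D. Inauen, M. Lewicka, Full flexibility of the Monge--Amp\`ere system in codimension $d_*-d+1$, arXiv:2603.28909.

\bibitem[CaSz]{CaSz} W. Cao, L. Sz\'ekelyhidi Jr., Global Nash--Kuiper theorem for compact manifolds, \emph{J. Differential Geom.} 122 (2022), 35--68.

\bibitem[CDS]{CDS} S. Conti, C. De Lellis, L. Sz\'ekelyhidi Jr., $h$-principle and rigidity for $C^{1,\alpha}$ isometric embeddings, in \emph{Nonlinear Partial Differential Equations}, Abel Symp. 7, Springer, 2012, 83--116.

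\bibitem[CoMa]{CoMa} S. Conti, F. Maggi, Confining thin elastic sheets and folding paper, \emph{Arch. Ration. Mech. Anal.} 187 (2008), 1--48.

\bibitem[vdD]{vdD} L. van den Dries, \emph{Tame Topology and O-minimal Structures}, Cambridge Univ. Press, 1998.

\bibitem[ErSe]{ErSe} P. Erd\H{o}s, J.L. Selfridge, On a combinatorial game, \emph{J. Combin. Theory Ser. A} 14 (1973), 298--301.

\bibitem[GMM]{GMM} J.A. G\'alvez, A. Mart\'{\i}nez, P. Mira, The space of solutions to the Hessian one equation in the finitely punctured plane, \emph{J. Math. Pures Appl.} 84 (2005), 1744--1757.

\bibitem[Ina]{Ina} D. Inauen, Flexibility of codimension one $C^{1,\theta}$ isometric immersions, arXiv:2603.08382.

\bibitem[InLe]{InLe} D. Inauen, M. Lewicka, Flexibility for the Monge--Amp\`ere system implies flexibility for isometric immersions into Riemannian manifolds, arXiv:2611.24712.

\bibitem[Jor]{Jor} K. J\"orgens, \"Uber die L\"osungen der Differentialgleichung $rt-s^2=1$, \emph{Math. Ann.} 127 (1954), 130--134.

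\bibitem[Kal]{Kal} A. K\"all\'en, Isometric embedding of a smooth compact manifold with a metric of low regularity, \emph{Ark. Mat.} 16 (1978), 29--50.

\bibitem[Kui]{Kui} N.H. Kuiper, On $C^1$-isometric imbeddings I, II, \emph{Indag. Math.} 17 (1955), 545--556, 683--689.

\bibitem[Lew]{Lew} M. Lewicka, The Monge--Amp\`ere system: convex integration in arbitrary dimension and codimension, arXiv:2210.04363.

\bibitem[LMP]{LMP} M. Lewicka, L. Mahadevan, M.R. Pakzad, The Monge--Amp\`ere constraint: matching of isometries, density and regularity, and elastic theories of shallow shells, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 34 (2017), 45--67.

\bibitem[LePa]{LePa} M. Lewicka, M.R. Pakzad, Convex integration for the Monge--Amp\`ere equation in two dimensions, \emph{Anal. PDE} 10 (2017), 695--727.

\bibitem[LPS]{LPS} S. Li, M.R. Pakzad, A. Schikorra, Fractional Sobolev isometric immersions of planar domains, arXiv:2103.01723.

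\bibitem[LiPa]{LiPa} Z. Liu, M.R. Pakzad, Rigidity and regularity of codimension-one Sobolev isometric immersions, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} 14 (2015), 767--817.

\bibitem[Min]{Min} G.J. Minty, Monotone (nonlinear) operators in Hilbert space, \emph{Duke Math. J.} 29 (1962), 341--346.

\bibitem[Nas]{Nas} J. Nash, $C^1$ isometric imbeddings, \emph{Ann. of Math.} 60 (1954), 383--396.

\bibitem[Ots]{Ots} T. \^Otsuki, Isometric imbedding of Riemann manifolds in a Riemann manifold, \emph{J. Math. Soc. Japan} 6 (1954), 221--234.

\bibitem[Pak]{Pak} M.R. Pakzad, On the Sobolev space of isometric immersions, \emph{J. Differential Geom.} 66 (2004), 47--69.

\bibitem[Sve]{Sve} V. \v{S}ver\'ak, On regularity for the Monge--Amp\`ere equation without convexity assumptions, preprint, Heriot-Watt University, 1991.

\end{thebibliography}
\end{document}
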